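# Sub-Gaussian diffusions exist on every doubling, linearly connected metric space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete metric space carries a doubling measure and a symmetric diffusion with sub-Gaussian heat kernel estimates if and only if it is doubling and linearly connected. We also determine the set of possible walk dimensions, up to its endpoint, in terms of the lengths of chains in the space. In particular, every complete doubling geodesic space carries, in its given metric, a diffusion of every walk dimension $\beta>2$. No symmetry, self-similarity or dimension bound is assumed.

## 1. Introduction

Kelleher, Panzo, Brzoska and Teplyaev [KPBT] proved resistance estimates for repeated barycentric subdivisions, as a step towards a diffusion on the limit space, the hexacarpet. They conjectured that a Dirichlet form exists there, and that forms and exponents are far from unique. Behind these conjectures is the basic existence problem of analysis on fractals: *which spaces carry a diffusion with sub-Gaussian heat kernel estimates, and with which exponents?* We solve this problem for general metric spaces.

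Throughout, $(X,d)$ is a complete metric space with at least two points, and balls are closed. It is *doubling* if every ball is covered by boundedly many balls of half the radius. It is *linearly connected* if any $x,y$ lie in a connected set of diameter at most $Cd(x,y)$.

Let $\mathcal W(X)$ be the set of $\beta>1$ for which there exist a doubling measure $\mu$ of full support and a strongly local regular Dirichlet form on $L^2(X,\mu)$, with a continuous heat kernel satisfying, for all $t>0$,
$$
p_t(x,y)\le \frac{C}{\mu(B(x,t^{1/\beta}))}\exp\Big(-c\Big(\frac{d(x,y)^\beta}{t}\Big)^{\frac1{\beta-1}}\Big),\tag{1.1}
$$
$$
p_t(x,y)\ge \frac{c}{\mu(B(x,t^{1/\beta}))}\qquad\text{if }d(x,y)\le ct^{1/\beta}.\tag{1.2}
$$
The number $\beta$ is the *walk dimension*. These estimates imply the parabolic and elliptic Harnack inequalities [BGK].

Let $n_\varepsilon(x,y)$ be the least number of steps of length at most $\varepsilon$ in a chain from $x$ to $y$. The *chain exponent* $\alpha_*(X)\in[1,\infty]$ is the infimum of those $\alpha$ for which, for some $C$,
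$$
n_\varepsilon(x,y)\le C\,(d(x,y)/\varepsilon)^\alpha\qquad\text{whenever }0<\varepsilon\le d(x,y).
$$

**Theorem 1.** *For every complete doubling metric space $X$,*
$$
(2\alpha_*(X),\infty)\ \subset\ \mathcal W(X)\ \subset\ [2\alpha_*(X),\infty).
$$

The second inclusion is due to Murugan [Mu1]. The first is the new result. The endpoint belongs to $\mathcal W(X)$ for some spaces and not for others (Section 7).

**Corollary 2.** *A complete metric space has $\mathcal W(X)\neq\emptyset$ if and only if it is doubling and linearly connected.*

**Corollary 3.** *Every complete doubling geodesic space carries, for every $\beta>2$, a diffusion satisfying (1.1) and the matching lower bound for all $x,y,t$.*

**Corollary 4.** *The hexacarpet, with a metric in which level-$n$ cells have diameter comparable to $2^{-n}$, has $\mathcal W\supset(2,\infty)$. All sufficiently large walk dimensions occur on each of the following spaces:*

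- *a connected self-similar set generated by at least two cubes of a regular subdivision of $[0,1]^n$;*
- *a connected Julia set of a hyperbolic rational map;*
- *the boundary of a one-ended hyperbolic group, with a visual metric.*

### Previous results

On a prescribed fractal, sub-Gaussian diffusions have been constructed using finite ramification [BP, Ki1], symmetry [BB1, KZ, CQ1], or Kigami's conductive homogeneity condition in low dimension [Ki2]. Cao and Qiu [CQ2] found a carpet-like fractal with no standard self-similar energy. Sturm's construction on general spaces [St] gives Gaussian bounds under a measure contraction hypothesis.

Barlow [Ba] and Murugan [Mu3] determined which pairs of volume growth and walk dimension occur, by building a space for each pair. The fact that one fixed geodesic space can carry every $\beta>2$ was recently recorded for $[0,1]$ by Anttila and Anttila [AA], who credit Murugan with the observation.

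There are also general characterizations of (1.1)–(1.2) [BB2, GHL], culminating in Eriksson-Bique's proof of the resistance conjecture [EB]. Kajino and Murugan [KM] showed how the walk dimension can be changed by changing the metric and the measure. These results start from a given Dirichlet form.

Theorem 1 produces the form from the metric alone. It is an analogue for diffusions of the theorem that every complete doubling space carries a doubling measure [VK, LS]. As in that theorem, the measure is part of the conclusion. This is unavoidable: on $[0,1]$ with Lebesgue measure only $\beta=2$ occurs.

Our forms are not asserted to be self-similar. Thus Corollary 4 gives existence and non-uniqueness on the hexacarpet, with every time scaling factor $2^\beta>4$, but it does not identify the scaling limit of the simple random walks in [BKN, KPBT].

### Method

We start with a very fine metric graph and correct its conductances one scale at a time, from small scales to large. At each scale we lay a sparse network of highly conducting wires and make the rest of the space nearly insulating. We insert boundedly many resistors per ball and tune each to have conductance exactly one.

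The resulting estimates at the next scale have constants that *do not depend on the constants at the previous scale*. So errors do not accumulate, and no exact renormalization is needed.

Scale-by-scale choices of weights go back to [VK] for measures and appear in [CP] for metrics. Our network is related in spirit to the straightening of arcs by Tukia and Mackay [Ma]. Gaining a small factor by spreading a cutoff over many layers is an idea from [BB2, AB].

## 2. The inductive statement

### The heat kernel criterion

Let $(Y,d)$ have compact balls and a doubling measure $m$. Let $(\mathcal E,\mathcal F)$ be a strongly local regular Dirichlet form on $L^2(m)$, with energy measures $\Gamma(u)$. Let $\Psi$ be an increasing homeomorphism of $[0,\infty)$ with $(R/r)^{\beta_1}\le\Psi(R)/\Psi(r)\le(R/r)^{\beta_2}$ for $r\le R$, where $1<\beta_1\le\beta_2$. Consider the following conditions for all balls $B=B(y,r)$, where $CB=B(y,Cr)$.

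**(PI)** For all $u\in\mathcal F$, $\ \inf_{c}\int_B|u-c|^2dm\le C\Psi(r)\,\Gamma(u)(CB)$.

**(CS)** There is $\varphi\in\mathcal F$ with $0\le\varphi\le1$, equal to $1$ near $B$ and supported in $CB$, such that for all quasi-continuous $u\in\mathcal F$,
$$
\int u^2d\Gamma(\varphi)\le C\,\Gamma(u)(CB)+\frac C{\Psi(r)}\int_{CB}u^2dm .
$$

**Theorem 5** (known). *Conditions (PI) and (CS) together are equivalent to the existence of a continuous heat kernel such that, with $s=\Psi^{-1}(t)$,*
$$
p_t(x,y)\le\frac C{m(B(x,s))}\exp\Big(-c\sup_{r>0}\Big(\frac{c\,d(x,y)}r-\frac t{\Psi(r)}\Big)\Big),\tag{2.1}
$$
*and $p_t(x,y)\ge c/m(B(x,s))$ for $d(x,y)\le cs$. In that case the semigroup is conservative. Moreover, there is $\gamma>0$ such that for $d(x,x')\le s$ and $t\le t'\le 2t$,*
$$
|p_t(x,y)-p_{t'}(x',y)|\le \frac{C}{m(B(x,s))}\Big(\frac{d(x,x')+\Psi^{-1}(t'-t)}s\Big)^\gamma .\tag{2.2}
$$
*The constants in the conclusions depend only on those in the hypotheses.*

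This is [GHL, Theorem 1.2]. See [KM, Theorem 4.5] for a version including bounded spaces, and [Mu2, Lemma 6.2] for this form of (CS). Conservativeness and (2.2) are standard consequences [BGK, GT].

### Nets and cables

Let $X$ be doubling and fix $\alpha_*(X)<\alpha<\beta/2$.

**Lemma 6.** *There is $A_0$ such that, for $0<\varepsilon\le d(x,y)$, some $\varepsilon$-chain from $x$ to $y$ has at most $A_0(d(x,y)/\varepsilon)^\alpha$ steps and lies in $B(x,A_0d(x,y))$.*

*Proof.* Since $\alpha>\alpha_*$, there is $q\ge2$ such that any two points at distance at most $r$ are joined by an $r/q$-chain with at most $q^\alpha$ steps. Start with $r=d(x,y)$ and refine every step repeatedly. The $j$th chain has at most $q^{j\alpha}$ steps, each of length at most $rq^{-j}$. It lies within $\sum_{i\ge1}q^\alpha rq^{-i}\le q^\alpha r$ of $x$. ∎

Until Section 6, assume $\operatorname{diam}X>2$. Let $L\ge10$ be a large number, chosen later, and put $r_k=L^k$. Let $V_0$ be a maximal $1$-separated set containing a base point $o$. Let $V_k$ be a maximal $r_k$-separated subset of $V_{k-1}$. Every point of $X$ is within $2r_k$ of $V_k$.

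Let $G_k$ be the graph on $V_k$ joining distinct points at distance at most $5r_k$. By doubling and Lemma 6 there are $A,Q\ge1$, independent of $k$ and $L$ and unchanged by rescaling $d$, such that:

**(G1)** For $R\ge1$, a ball of radius $Rr_k$ contains at most $AR^Q$ points of $V_k$.

**(G2)** Distinct $v,v'\in V_k$ are joined by a $G_k$-path in $B(v,Ad(v,v'))$ with at most $A(d(v,v')/r_k)^\alpha$ edges.

For each edge $vv'$ of $G_0$, attach to $X$ an interval of length $d(v,v')$, called a *cable*. Extend $d$ by taking shortest routes through $X$ and the cables. Distances in $X$ do not change. Let $Y$ be the union of the cables, with the metric $d$ and length measure $ds$. Every point of $Y$ is within $3r_k$ of $V_k$. Distances less than $1$ in $Y$ are path distances. Until Section 6, balls are taken in $Y$.

Let $\mathcal H$ be the space of bounded continuous functions on $Y$ that are $H^1$ on each cable. For a positive continuous function $a$, put $\Gamma_a(u)=a|u'|^2ds$. Define
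$$
\nu=Q+5\alpha,\qquad t_0=L^{Q+\alpha},\qquad \delta(t)=t^{-\nu}\mathbf 1_{\{t<t_0\}}\quad(t\ge1).
$$

Given $\lambda$ and $K$, call a pair $(a,m)$, where $m$ is a measure on $Y$, **$k$-good** if the following hold for every $v\in V_k$, with $B_v=B(v,\lambda r_k)$.

**(M)** $1\le m(B(v,3r_k))\le K$.

**(R)** $|u(v)-u(v')|^2\le\Gamma_a(u)(B_v)$ for every neighbour $v'$ of $v$ in $G_k$ and every $u\in\mathcal H$.

**(C)** There is $\varphi_v\in\mathcal H$ with $0\le\varphi_v\le1$, equal to $1$ on $B(v,3r_k)$ and to $0$ outside $B_v$, such that for all $u\in\mathcal H$ and $t\ge1$,
$$
\int u^2d\Gamma_a(\varphi_v)\le K\big(t\,\Gamma_a(u)(B_v)+u(v)^2+\delta(t)\|u\|_\infty^2\big).
$$

In the end we use (C) only with $t=t_0$, where its last term vanishes. The other values of $t$ are needed to close the induction.

**Proposition 7.** *There are $\lambda,K,L,C_\sharp$, depending only on $A,Q,\alpha,\beta$, with the following properties. The pair $(5,ds)$ is $0$-good. If $(a,m)$ is $k$-good, there is $w:Y\to(0,\infty)$ with*
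$$
|\log w|\le C_\sharp,\qquad \operatorname{Lip}(\log w)\le C_\sharp/r_k,
$$
*such that $(wa,L^{-\beta}wm)$ is $(k+1)$-good.*

The first assertion holds whenever $\lambda\ge4A+5$ and $K$ is large in terms of $A,Q,\alpha$. Indeed, (M) follows from (G1), and (R) from Cauchy–Schwarz on one cable. For (C), take $\varphi_v=\min\{1,(4-d(v,\cdot))_+\}$. By (G2), each point of $B(v,4)$ is joined to $v$ by a path of bounded length in $B_v$. Hence $\sup_{B(v,4)}u^2\le C(u(v)^2+\Gamma_5(u)(B_v))$, which gives (C).

Sections 3 and 4 prove the inductive step. **In these two sections, $C,C_0,C_1,\lambda,\kappa$ depend only on $A,Q,\alpha$, and never on $K$ or $L$.** The number $L$ is taken sufficiently large in terms of $A,Q,\alpha,\beta,K$.

## 3. A sparse network

Fix $k$ and measure distances in units of $r_k$. Write $V=V_k$, $G=G_k$ and $Z=V_{k+1}$. Let $D$ be the graph distance of $G$, and put $N(S,s)=\{v\in V:D(v,S)\le s\}$. Since $d\le5D$, (G1) gives
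$$
\#N(v,s)\le Cs^Q\quad(s\ge1),\qquad \sum_{x\in V}2^{-D(v,x)/2}\le C.\tag{3.1}
$$
Put $b=\lfloor L^{1/4}\rfloor$.

**Lemma 8.** *Neighbours $z,z'$ in $G_{k+1}$ are joined by a simple $G$-path $(\gamma_i)$ in $B(z,CL)$, with at most $CL^\alpha$ edges, such that*
$$
|i-j|\le2D(\gamma_i,\gamma_j)\qquad\text{whenever }D(\gamma_i,\gamma_j)\le L^{1/3}.\tag{3.2}
$$

*Proof.* Charge $c(v)=\exp\big(L^{-1/2}(d(v,z)-5AL)_+\big)\ge1$ for a step to $v$, and take a cheapest path from $z$ to $z'$. It is simple, and by (G2) it costs at most $A(5L)^\alpha$. This bounds its length and confines it to $B(z,(5A+1)L)$.

Suppose $n=D(\gamma_i,\gamma_j)\le L^{1/3}$ and $j-i>2n$. The subpath from $\gamma_i$ to $\gamma_j$ costs at least $2n\,c(\gamma_i)e^{-10L^{-1/6}}$. A geodesic between these points costs at most $n\,c(\gamma_i)e^{5L^{-1/6}}$. For large $L$ this contradicts minimality. ∎

A **gate** of a set $T\subset V$ is a path $g=(g_i)_{|i|\le200b}$ in $T$ such that
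$$
|i-j|\le2D(g_i,g_j)\ \text{ for all }i,j,\qquad T\cap N(g_0,100b)\subset g .
$$
Its *centre* is $g_0$, its *core* is $\{g_i:|i|<10b\}$, and its *arms* are $g^\pm=\{g_i:\pm i\ge10b\}$. The two arms are at $D$-distance at least $10b$.

**Lemma 9.** *There are a set $T$ with $Z\subset T\subset V$ and a family of gates of $T$ with the following properties. Write $T^\circ$ for $T$ with the cores removed.*

**(N1)** *A ball of radius $L$ contains at most $C_0L^\alpha$ points of $T$ and at most $C_0$ centres. The centres are at $D$-distance more than $1000b$ from each other and from $Z$.*

**(N2)** *Every $x\in T$ is joined to a point of $Z$ by a path in $T\cap B(x,C_0L)$. Neighbours $z,z'$ in $G_{k+1}$ are joined by a path in $T\cap B(z,C_0L)$.*

**(N3)** *$T^\circ$ is partitioned into sets, called plates, of $d$-diameter at most $C_0L$ and at mutual $D$-distance at least $10b$.*

In particular, each arm lies in a single plate.

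*Proof.* Put $h=1000b$. For every edge of $G_{k+1}$ choose a path as in Lemma 8, called a *wire*. By (G1) we can colour the wires with at most $C$ colours so that wires of the same colour are at $d$-distance more than $L$.

*Pieces.* We process the colours in order, retaining certain subpaths of each wire, called *pieces*. Pieces of earlier colours are called older.

For a wire $\gamma$, start at the index $i=0$. Let $j>i$ be the first index for which $\gamma_j$ is within $D$-distance $h$ of some older piece $P$. If there is none, retain the rest of the wire from $\gamma_i$ and stop. Otherwise retain $\gamma_i,\dots,\gamma_j$, and let $i'\ge j$ be the last index with $D(\gamma_{i'},P)\le h$. Join both $\gamma_j$ and $\gamma_{i'}$ to $P$ by paths of length at most $h$, called *links*. Then repeat from $i'$.

A wire uses each older piece at most once, and comes near at most $C$ other wires. By induction on the colour, each wire produces at most $C$ pieces and links.

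Let $T$ be the union of $Z$, the pieces and the links. The pieces and links of one wire, together with the older pieces it uses, form a connected set of diameter at most $CL$ containing both ends of the wire. This gives (N2). The bound on the number of points of $T$ follows from Lemma 8.

Let $J$ consist of $Z$ and all endpoints of pieces. It has at most $C$ points in a ball of radius $L$. We claim:

$(*)$ *If $x$ lies on a piece $P$ and $D(x,J)>3h$, then every $y\in T\cap N(x,h)$ lies on $P$ and on no other piece.*

Indeed, $D(y,J)>2h$, so $y$ is neither in $J$ nor on a link. Suppose $y$ lies on a piece of another wire. The two wires have different colours. So one of $x,y$ is an interior point of a piece and is within $h$ of an older piece, contrary to the construction. If instead $y$ lies on another piece of the same wire, then (3.2) gives an endpoint of $P$ within $2h$ of $x$. This is also impossible, and $(*)$ follows.

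*Gates.* For each piece $P$ and each $x\in J$ within $3h$ of it, mark the smallest subpath of $P$ containing $P\cap N(x,3h)$. By (3.2) this subpath has at most $12h$ edges. The unmarked vertices of $P$ form at most $C$ subpaths, called *runs*. On each run with at least $10h$ edges place two gates, centred $h$ steps from its two ends. They are gates by $(*)$ and (3.2).

Distinct centres on the same piece are more than $2h$ steps apart. So $(*)$ and (3.2) also give the remaining assertions of (N1).

*Plates.* Define the plates as the classes of $T^\circ$ under chains whose steps have $D$-length less than $10b$. By $(*)$ and (3.2), the part of a run between its two cores is a whole plate. Its diameter is at most $CL$.

The rest of $T^\circ$ is covered by $Z$, the links, the marked subpaths, the short runs and the ends of the long runs. It therefore has at most $Ch$ points in any ball of radius $L$. Each step of a chain has $d$-length at most $50b$, and $Ch\cdot50b<L$. So a chain of distinct points of this set cannot leave the ball of radius $L$ about its first point. This proves (N3). ∎

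## 4. Proof of the inductive step

For $z\in Z$ put $B_z^*=B(z,(C_0+7)L)$. By (N2) and (G2), we can fix $\lambda\ge\max\{4A+5,C_0+8\}$ so that:

- every point of $T\cap B_z^*$ is joined to $z$ by a path in $T\cap B(z,(\lambda-1)L)$;
- every point of $V\cap B^*_z$ is joined to $z$ by a $G$-path in $B(z,(\lambda-1)L)$ with at most $CL^\alpha$ edges.

The balls $B_v=B(v,\lambda)$, $v\in V$, have bounded overlap. By (G2) there is $\kappa$ such that $D(v,v')\le\kappa$ whenever $B_v\cap B_{v'}\ne\emptyset$.

Let $(a,m)$ be $k$-good, with cutoffs $\varphi_v$.

### Step 1. The weight

Put $M=L^\alpha$ and $\eta=M2^{-b/2}$. As $L\to\infty$, $\eta$ decays faster than every power of $L$. Give each gate a parameter $\theta_g\in[1,M]$. Let $\theta(x)=\theta_g$ on the core of $g$, and $\theta(x)=M$ on $T^\circ$. Define
$$
\omega(v)=\max\Big\{\eta,\ \max_{x\in T}\theta(x)2^{-D(v,x)}\Big\},\qquad v\in V.
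$$
Call $v$ **remote** if $D(v,T)\ge b/2$. Then $\omega(v)=\eta$. Put
$$
\xi_v=(4-d(v,\cdot))_+,\qquad \widetilde w=\sum_{v\in V}\omega(v)\xi_v,\qquad \widetilde\Gamma=\Gamma_{\widetilde wa}.
$$
The values of $\omega$ at neighbours differ by a factor of at most $2$. Hence $C^{-1}\omega(v)\le\widetilde w\le C\omega(v)$ on $B_v$.

For a simple path $\sigma$ from $x$ to $y$, condition (R), Cauchy–Schwarz and bounded overlap give
$$
|u(x)-u(y)|^2\le C\Big(\sum_{v\in\sigma}\frac1{\omega(v)}\Big)\,\widetilde\Gamma(u)\Big(\bigcup_{v\in\sigma}B_v\Big).\tag{4.1}
$$
Condition (C) gives
$$
\int u^2d\widetilde\Gamma(\varphi_v)\le CK\big(t\,\widetilde\Gamma(u)(B_v)+\omega(v)u(v)^2+\omega(v)\delta(t)\|u\|_\infty^2\big).\tag{4.2}
$$

For a function $f:V\to[0,1]$ that is $1/b$-Lipschitz for $D$, define
$$
If=\frac{\sum_vf(v)\varphi_v}{\sum_v\varphi_v}\in\mathcal H .
$$
The denominator is at least $1$. Call $v$ *active for $f$* if $f$ is not constant on $N(v,\kappa)$. On $B_v$ we have $|If-f(v)|\le\kappa/b$, and $If=f(v)$ there if $v$ is not active. Since $(If)'=\sum_v(f(v)-If)\varphi_v'/\sum_v\varphi_v$, it follows that
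$$
|(If)'|\le\frac\kappa b\sum_{v\text{ active for }f}|\varphi_v'|.\tag{4.3}
$$

### Step 2. Tuning the gates

For a gate $g$ put
$$
\Omega_g=\bigcup_{v\in N(g_0,20b)}B_v,\qquad F_g^\pm=g^\pm\cap N(g_0,20b).
$$
The sets $\Omega_g$ are disjoint. On $\Omega_g$, the weight $\widetilde w$ depends on no parameter other than $\theta_g$. Define the conductance
$$
c_g(\theta_g)=\min\{\widetilde\Gamma(H)(\Omega_g):\ H\in\mathcal H,\ H=0\text{ on }F_g^-,\ H=1\text{ on }F_g^+\}.
$$
Since $\Omega_g$ is a finite union of closed segments, there is a minimizer with values in $[0,1]$. The function $c_g$ is continuous, because $\log\widetilde w$ depends continuously on $\theta_g$, uniformly on $\Omega_g$.

If $\theta_g=M$, then (4.1) along $g_{-10b},\dots,g_{10b}$ gives $c_g(M)\ge M/(Cb)\ge1$.

If $\theta_g=1$, test with $If$, where $f=\min\{1,(D(\cdot,g^-)/b-1)_+\}$. An active vertex $v$ whose ball meets $\Omega_g$ lies in $N(g_0,21b)$ and satisfies $b-\kappa\le D(v,g^-)\le2b+\kappa$. So $D(v,T^\circ)\ge b/2$, and
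$$
\omega(v)\le\eta+\sum_{|i|<10b}2^{-D(v,g_i)}.
$$
By (3.1), these values of $\omega$ sum to at most $C(b^Q\eta+b)\le Cb$. Now (4.3), and (4.2) with $u=1$ and $t=1$, give $c_g(1)\le CK/b\le1$.

We may therefore **fix each $\theta_g$ so that $c_g(\theta_g)=1$.** Let $H_g$ be a minimizer with values in $[0,1]$. We claim that
$$
\int_{\Omega_g}u^2d\widetilde\Gamma(H_g)\le2\max_{F_g^+}u^2+4\widetilde\Gamma(u)(\Omega_g)\qquad(u\in\mathcal H).\tag{4.4}
$$
By minimality, there are numbers $s_x$ such that every $\phi\in\mathcal H$ vanishing on $F_g^-$ satisfies
$$
\int_{\Omega_g}\widetilde wa\,H_g'\phi'\,ds=\sum_{x\in F_g^+}s_x\phi(x).
$$
Comparing $H_g$ with $\min\{1,H_g+\varepsilon\phi\}$ for $\phi\ge0$ shows that $s_x\ge0$. Taking $\phi=H_g$ shows that $\sum s_x=1$. Finally, take $\phi=u^2H_g$ and use $2|uH_gu'H_g'|\le\frac12u^2|H_g'|^2+2|u'|^2$. This proves (4.4).

### Step 3. Resistance at the new scale

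Fix $z\in Z$ and $u\in\mathcal H$, and put $E=\widetilde\Gamma(u)(B(z,\lambda L))$. We claim that
$$
|u(x)-u(z)|^2\le CE\qquad(x\in T^\circ\cap B_z^*).\tag{4.5}
$$

Consider a gate $g$ meeting $B(z,(\lambda-1)L)$. By (4.1), the values of $u$ on each arm span an interval of length at most $(CbE/M)^{1/2}\le\sqrt E$. If there is a gap between these two intervals, an affine image of a truncation of $u$ is admissible for $c_g=1$. So the gap has length at most $\sqrt E$. Thus $u$ oscillates by at most $3\sqrt E$ on $g^-\cup g^+$.

Join $z$ to $x$ by a simple path in $T\cap B(z,(\lambda-1)L)$. By (N1) it has at most $CM$ vertices and meets at most $C$ cores. It can enter or leave a core only through an arm of the same gate. Whenever it is about to enter a core, skip to the vertex following its last visit to that core.

There are at most $C$ skips, and each changes $u$ by at most $3\sqrt E$. The remaining subpaths lie in $T^\circ$, where $\omega=M$. By (4.1), each changes $u$ by at most $C\sqrt E$. This proves (4.5).

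### Step 4. The new cutoff

Let $S$ be the union of $V\cap B(z,4L)$ and all plates meeting $B(z,5L)$. Then $S\subset B(z,(C_0+5)L)$, and every other plate is at $D$-distance at least $10b$ from $S$. Put
$$
f=\min\{1,(2-D(\cdot,S)/b)_+\}.
$$
On the $b$-neighbourhood of each plate, $f$ is constant, with value $0$ or $1$.

For the rest of Steps 4 and 5, $g$ ranges over the gates with centre in $B(z,(C_0+6)L)$. There are at most $C$ of them, and their arms and the sets $\Omega_g$ lie in $B_z^*$. All other gates are at $d$-distance at least $L/2$ from the support of $f$. Put
$$
\chi_g=\min\{1,(13-D(\cdot,g_0)/b)_+\},\qquad\psi_g=I\chi_g,
$$
$$
U_g=f(g^-)(1-H_g)+f(g^+)H_g .
$$
The function $\psi_g$ vanishes outside $\Omega_g$. Define
$$
\Phi_z=\Big(1-\sum_g\psi_g\Big)If+\sum_g\psi_gU_g .
$$

Then $0\le\Phi_z\le1$, and $\Phi_z=0$ outside $B_z^*$. Also $\Phi_z=1$ on $B(z,3L)$. Indeed, $If=1$ there, and if $\Omega_g$ meets this ball then both arms of $g$ lie in $S$, so $U_g=1$. Since $Z$ lies in the plates and far from the centres,
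$$
\Phi_z\text{ is constant on }B(z',4)\text{ for every }z'\in Z.\tag{4.6}
$$

Differentiating gives
$$
|\Phi_z'|\le\Big(1-\sum_g\psi_g\Big)|(If)'|+\sum_g|\psi_g'|\,|U_g-If|+\sum_g\psi_g|H_g'|.
$$
We apply (4.3) to the first two terms.

Let $v$ be active for $f$. Then $D(v,T^\circ)>b-\kappa$. If $D(v,g_0)\le12b-\kappa$ for some $g$, then $\psi_g=1$ on $B_v$, so $v$ does not contribute to the first term. Otherwise $v$ is farther than $2b-\kappa$ from every core, and so is remote.

Next let $V_g$ be the set of vertices that are active for $\chi_g$ and not remote. For $v\in V_g$, let $\pi v$ be a $D$-nearest point of $T$. We have $12b-\kappa\le D(v,g_0)\le13b+\kappa$ and $D(v,\pi v)<b/2$. Hence $\pi v\in F_g^-\cup F_g^+$. On $B_v$ we therefore have $If=f(\pi v)=U_g(\pi v)$, and so $|U_g-If|\le|H_g-H_g(\pi v)|$.

Writing $V_{\rm rem}$ for the set of remote vertices in $B_z^*$, we obtain the inequality of measures
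$$
\widetilde\Gamma(\Phi_z)\le C\sum_g\mathbf 1_{\Omega_g}\widetilde\Gamma(H_g)+\frac C{b^2}\sum_{v\in V_{\rm rem}}\widetilde\Gamma(\varphi_v)+\frac C{b^2}\sum_g\sum_{v\in V_g}|H_g-H_g(\pi v)|^2\,\widetilde\Gamma(\varphi_v).\tag{4.7}
$$

### Step 5. The cutoff inequality

Fix $t\ge1$ and put
$$
\Theta=tE+u(z)^2+\delta(t)\|u\|_\infty^2 .
$$
By (4.5), $u^2\le C\Theta$ on $T^\circ\cap B_z^*$. We integrate $u^2$ against each of the three terms in (4.7).

*First term.* By (4.4), it contributes at most $C\Theta$.

*Second term.* We have $\#V_{\rm rem}\le CL^Q$, so $\eta\,\#V_{\rm rem}\le t_0^{-\nu}\le1$ for large $L$. By (4.2),
$$
\sum_{v\in V_{\rm rem}}\int u^2d\widetilde\Gamma(\varphi_v)\le CK\Big(\Theta+\eta\sum_{v\in V_{\rm rem}}u(v)^2\Big).
$$
If $t<t_0$, then $\eta\sum u(v)^2\le t_0^{-\nu}\|u\|_\infty^2\le\Theta$.

Suppose $t\ge t_0$. Since $\omega\ge\eta$ everywhere, (4.1) and the choice of $\lambda$ give $\eta|u(v)-u(z)|^2\le CL^\alpha E$. Hence
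$$
\eta\sum_{v\in V_{\rm rem}} u(v)^2\le2u(z)^2+CL^{Q+\alpha}E\le C\Theta.
$$
In both cases the second term contributes at most $CKb^{-2}\Theta$.

*Third term.* Let $\phi\in\mathcal H$ and $v\in V_g$. Then $\omega(v)=M2^{-D(v,\pi v)}$. Along a geodesic $v=v_0,\dots,v_n=\pi v$ we therefore have $\omega(v_i)\ge2^i\omega(v)$. By (R) and Cauchy–Schwarz,
$$
\omega(v)|\phi(v)-\phi(\pi v)|^2\le C\Big(\sum_i2^{-i/2}\,\widetilde\Gamma(\phi)(B_{v_i})^{1/2}\Big)^2\le C\sum_i2^{-i/2}\,\widetilde\Gamma(\phi)(B_{v_i}).
$$
Here $i=D(v,v_i)$ and $B_{v_i}\subset\Omega_g$. Summing over $v$ and using (3.1) gives
$$
\sum_{v\in V_g}\omega(v)|\phi(v)-\phi(\pi v)|^2\le C\,\widetilde\Gamma(\phi)(\Omega_g).
$$
Now apply (4.2) to $\phi-\phi(\pi v)$, with $bt$ in place of $t$. Since $M\le b^{5\alpha}$,
$$
\sum_{v\in V_g}\omega(v)\delta(bt)\le CMb^{Q-\nu}\delta(t)\le C\delta(t).
$$
It follows that
$$
\sum_{v\in V_g}\int|\phi-\phi(\pi v)|^2d\widetilde\Gamma(\varphi_v)\le CKb\,\big(t\,\widetilde\Gamma(\phi)(\Omega_g)+\delta(t)\|\phi\|_\infty^2\big).\tag{4.8}
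$$
Because $0\le H_g\le1$ and $u(\pi v)^2\le C\Theta$,
$$
u^2|H_g-H_g(\pi v)|^2\le2|u-u(\pi v)|^2+C\Theta\,|H_g-H_g(\pi v)|^2 .
$$
Apply (4.8) to $u$ with the given $t$, and to $H_g$ with $t=1$. The third term then contributes at most $CKb^{-1}\Theta$.

Altogether,
$$
\int u^2d\widetilde\Gamma(\Phi_z)\le C(1+K/b)\,\Theta .
$$
We may assume $b\ge K$. Thus there is $C_1\ge1$, **independent of $K$ and $L$**, such that for every neighbour $z'$ of $z$ in $G_{k+1}$,
$$
|u(z)-u(z')|^2\le C_1E,\qquad\int u^2d\widetilde\Gamma(\Phi_z)\le C_1\Theta.\tag{4.9}
$$

### Step 6. The mass

Partition $Y$ into Borel sets $Y_z$ by assigning each point to a nearest point $z\in Z$. Then $B(z,4)\subset Y_z\subset B(z,3L)$. By (M), (3.1) and (N1),
$$
\int_{Y_z}C_1\widetilde w\,dm\le CK\sum_{v\in V\cap B(z,4L)}\omega(v)\le CK(L^Q\eta+ML^\alpha)\le CKL^{2\alpha}\le L^\beta .
$$
The last inequality is where we use $\beta>2\alpha$. Since $\int\xi_z\,dm\ge1$, we can choose $\tau_z\in[0,L^\beta]$ so that
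$$
w=C_1\widetilde w+\sum_{z\in Z}\tau_z\xi_z\qquad\text{satisfies}\qquad\int_{Y_z}w\,dm=L^\beta\quad\text{for every }z\in Z.
$$
Then $L^{-\beta}wm$ satisfies (M) at level $k+1$, with upper bound $C$.

We have $\Gamma_{wa}(u)\ge C_1\widetilde\Gamma(u)$ for every $u$. By (4.6), we also have $\Gamma_{wa}(\Phi_z)=C_1\widetilde\Gamma(\Phi_z)$. So (4.9) gives (R) at level $k+1$, and gives (C) with constant $C_1^2$.

Choose $K$ larger than $C_1^2$, the new constant in (M), and the constant needed at level $0$. Then choose $L$ large enough for all the preceding estimates. Finally, $\eta\le w\le CL^\beta$, and $w$ is $CL^\beta$-Lipschitz in units of $r_k$. This gives $C_\sharp$ and proves Proposition 7. ∎

## 5. All scales at once

From now on, constants may depend on $A,Q,\alpha,\beta$, and hence on $K$ and $L$.

Starting from $(a_0,m_0)=(5,ds)$, Proposition 7 gives weights $w_k$ and $k$-good pairs $(a_k,m_k)$. Define
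$$
q_0=\prod_{j\ge0}\frac{w_j}{w_j(o)},\qquad q_k=\frac{q_0}{w_0\cdots w_{k-1}},\qquad a=5q_0,\qquad m=q_0\,ds .
$$
Since $\sum_{j\ge k}C_\sharp/r_j\le C/r_k$, the product converges locally uniformly and $\log q_k$ is $C/r_k$-Lipschitz. Moreover,
$$
a=q_ka_k,\qquad m=r_k^\beta q_km_k .\tag{5.1}
$$
So on each ball of radius $Cr_k$, both $a$ and $m$ are comparable to constant multiples of $a_k$ and $m_k$.

By (M), $m(B(y,r))\asymp r_k^\beta q_k(y)$ for $6r_k\le r\le12r_{k+1}$. For $r\le12$, we have $m(B(y,r))\asymp rq_0(y)$. Hence $m$ is doubling.

Let $(\mathcal E,\mathcal F)$ be the closure in $L^2(m)$ of $u\mapsto\Gamma_a(u)(Y)$ on the compactly supported functions in $\mathcal H$. This is the usual weighted Dirichlet form of a metric graph. It is regular and strongly local, its energy measures are $\Gamma_a(u)$, and its elements agree locally with elements of $\mathcal H$.

**Lemma 10.** *This form satisfies (PI) and (CS) with $\Psi(r)=\max\{r^2,r^\beta\}$.*

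*Proof.* A ball of radius $r<1/2$ is an interval or a star with boundedly many arms, on which $q_0$ is comparable to a constant. There (PI) is elementary, and a Lipschitz cutoff gives (CS).

For the larger scales, we show that for each fixed $R$ and all $v\in V_k$,
$$
\int_{B(v,Rr_k)}|u-u(v)|^2dm\le C_R\,r_k^\beta\,\Gamma_a(u)(B(v,C_Rr_k)).\tag{5.2}
$$
For $y\in B(v,Rr_k)$ and $j\le k$, choose measurably a nearest point $x_j(y)\in V_j$. Put $x_{k+1}(y)=v$. Both $x_j(y)$ and $x_{j+1}(y)$ belong to $V_j$, and they are within $Cr_j$ of each other. By (G2) and (R),
$$
|u(x_j(y))-u(x_{j+1}(y))|^2\le C\,\Gamma_{a_j}(u)(B(x_j(y),Cr_j)).
$$
For $x\in V_j$, the set $\{y:x_j(y)=x\}$ has measure at most $Cr_j^\beta q_j(x)$. Thus (5.1) and bounded overlap give
$$
\int_{B(v,Rr_k)}|u\circ x_j-u\circ x_{j+1}|^2dm\le Cr_j^\beta\,\Gamma_a(u)(B(v,Cr_k)).
$$
Integration along cables gives the same bound, with $j=0$, for $u-u\circ x_0$. Summing the $L^2$ norms, which are bounded by a geometric series, proves (5.2).

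Now let $r\ge1/2$ and take the least $k\ge0$ with $r\le r_k$, so that $r_k\asymp r$. Then (5.2) gives (PI) for $B(y,r)$.

For (CS), let $\varphi$ be the maximum of the level-$k$ cutoffs $\varphi_v$ over $v\in V_k\cap B(y,5r_k)$. It equals $1$ on $B(y,2r_k)$, and $\Gamma_a(\varphi)\le\sum_v\Gamma_a(\varphi_v)$, a sum with boundedly many terms. Condition (C) with $t=t_0$, together with (5.1), gives
$$
\int u^2d\Gamma_a(\varphi_v)\le C\,\Gamma_a(u)(B(v,\lambda r_k))+Cq_k(v)u(v)^2 .
$$
By (M), (5.1) and (5.2),
$$
q_k(v)u(v)^2\le Cr_k^{-\beta}\int_{B(v,3r_k)}u^2dm+C\,\Gamma_a(u)(B(v,Cr_k)).
$$
These two inequalities prove (CS). ∎

## 6. Proof of Theorem 1

If $\beta\in\mathcal W(X)$, Theorem 5 gives (PI) and (CS), and hence the usual capacity upper bound. By [Mu1, Theorem 1.6], $n_\varepsilon(x,y)^2\le C(d(x,y)/\varepsilon)^\beta$ for $\varepsilon\le d(x,y)$. Thus $\beta\ge2\alpha_*$.

Conversely, let $\beta>2\alpha_*$. It remains to pass to a limit, which is a standard compactness argument (compare [Ch]).

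Apply Sections 2–5 and Theorem 5 to $(X,d/\varepsilon_n)$, where $\varepsilon_n\downarrow0$. All constants are independent of $n$. Multiply distances by $\varepsilon_n$ and times by $\varepsilon_n^\beta$, and normalize the measure so that $B(o,1)$ has mass one. We obtain cable systems $Y_n$, uniformly doubling measures $\mu_n$, and conservative heat kernels $p_t^n$. The conclusions of Theorem 5 hold uniformly in $n$, with
$$
\Psi_n(r)=\max\{\varepsilon_n^{\beta-2}r^2,\ r^\beta\}.
$$
This equals $r^\beta$ for $r\ge\varepsilon_n$.

Attach all the $Y_n$ to $X$. The resulting space has compact balls, and $Y_n$ is within Hausdorff distance $3\varepsilon_n$ of $X$. Along a subsequence, $\mu_n$ converges vaguely to a measure $\mu$ on $X$. Uniform doubling implies that $\mu$ is doubling and has full support. It also implies that $\mu_n(B(x_n,r))\asymp\mu(B(x,r))$ for large $n$, whenever $x_n\to x$.

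By (2.1), (2.2), symmetry and the Arzelà–Ascoli argument, we may pass to a further subsequence such that
$$
p_t^n(x_n,y_n)\to p_t(x,y)\qquad\text{whenever }x_n\to x,\ y_n\to y,\ t>0,
$$
where $p$ is continuous and symmetric. The lower bound (1.2) passes to the limit. So does (2.1) for each fixed $r$, and optimizing over $r$ gives (1.1).

Taking $r=t^{1/\beta}$ in (2.1) and using doubling gives
$$
\int_{\{y:\,d(x,y)>R\}}p_t^n(x,y)\,d\mu_n(y)\le Ce^{-cR/t^{1/\beta}}\qquad(t\ge\varepsilon_n^\beta).\tag{6.1}
$$
The same bound holds for $p_t$. Therefore the identity $\int p_t(x,y)\,d\mu(y)=1$ and the Chapman–Kolmogorov equation pass to the limit.

By continuity and (6.1), $p_t$ defines a $\mu$-symmetric, strongly continuous Feller semigroup $P_t$. Its Dirichlet form $\mathcal E$ is therefore regular [FOT, §1.4]. Suppose $u,v$ are compactly supported functions in its domain, and $u$ equals a constant $c$ near the support of $v$. By conservativeness, (1.1) and (6.1),
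$$
\mathcal E(u,v)=-\lim_{t\downarrow0}t^{-1}\langle P_t(u-c),v\rangle=0 .
$$
So $\mathcal E$ is strongly local, and $\beta\in\mathcal W(X)$. ∎

## 7. The corollaries and the endpoint

**Proof of Corollary 2.** A space carrying a doubling measure is doubling. So it suffices to show that a complete doubling space has $\alpha_*<\infty$ exactly when it is linearly connected.

A connected set of diameter $Cd(x,y)$ is covered by $C'(d(x,y)/\varepsilon)^Q$ balls of radius $\varepsilon/2$. Hence linear connectivity implies $\alpha_*<\infty$.

Conversely, take the closure of the union of the successively refined chains in Lemma 6. It is compact and is $\varepsilon$-chain connected for every $\varepsilon>0$, so it is connected. Its diameter is at most $2A_0d(x,y)$. ∎

**Proof of Corollary 3.** A geodesic space has $\alpha_*=1$. The full lower bound follows from (1.2) by the usual chaining argument along geodesics [GT]. ∎

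**Proof of Corollary 4.** Let $\mathcal T_n$ be the graph of triangles in the $n$th barycentric subdivision, two triangles being adjacent when they share a side. For nested sequences of triangles $x,y$, let $\ell(x,y)$ be the supremum of the levels at which their triangles are equal or adjacent. The hexacarpet is obtained by identifying $x$ and $y$ when $\ell(x,y)=\infty$.

Each triangle has exactly one side on the boundary of its parent. So triangles at graph distance at most two have equal or adjacent parents, and
$$
\ell(x,z)\ge\min\{\ell(x,y),\ell(y,z)\}-1.
$$
Frink's metrization lemma then gives a metric $d\asymp2^{-\ell}$. The space is compact. It is doubling because $\mathcal T_n$ has degree at most three.

The triangles of $\mathcal T_n$ touching the boundary of the original triangle form a connected subgraph. It has at most $3(n+1)2^n$ vertices. Indeed, each original corner belongs to $2^n$ triangles, and each of the $3\cdot2^{j-1}$ boundary vertices created at level $j$ belongs to $2^{n-j+1}$ triangles.

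The corresponding boundary layers of a cell and of its parent intersect. Summing over the ancestors of a triangle gives $\operatorname{diam}\mathcal T_n\le C(n+1)2^n$. Applying this inside two adjacent cells gives
$$
n_\varepsilon(x,y)\le C\,\frac{d(x,y)}\varepsilon\log\frac{2d(x,y)}\varepsilon .
$$
Thus $\alpha_*=1$, and Theorem 1 applies.

The other spaces are compact and doubling, so we need only linear connectivity.

For the self-similar sets, nearby cells of one level have finitely many relative positions. Hence disjoint cells are separated by a fixed multiple of their size. Any two points therefore lie in intersecting cells of size comparable to their distance, and cells are connected.

A connected hyperbolic Julia set is locally connected. Expansion with bounded distortion upgrades this to linear connectivity. For group boundaries, see [BK]. ∎

**The endpoint.** Brownian motion shows that $\mathcal W(\mathbb R^n)=[2,\infty)$.

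In contrast, form a comb by attaching to $[0,1]$ a segment of length $2^{-n}$ at each point $j2^{-n}\in(0,1)$ with $j$ odd. With its path metric, this space is compact, geodesic and doubling. We show that it has $\mathcal W=(2,\infty)$.

Suppose that $2\in\mathcal W$, with measure $\mu$. The base $[0,1]$ is porous, so it is $\mu$-null by the Lebesgue density theorem. Choose non-dyadic points $x_1,\dots,x_n\in[1/3,2/3]$ at mutual distances at least $1/(4n)$, and put $B_i=B(x_i,1/(10n))$.

By (CS) there is a cutoff supported in $B_i$, equal to $1$ near $x_i$, with energy at most $Cn^2\mu(B_i)$. Change it to be $1$ everywhere to the right of the cut point $x_i$. This does not increase its energy. The average of these $n$ functions has energy at most $C\mu(\bigcup_iB_i)$, which tends to $0$. Yet this average equals $0$ on a fixed neighbourhood of $0$ and equals $1$ on a fixed neighbourhood of $1$. This contradicts (PI).

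Thus neither inclusion in Theorem 1 can be replaced by an equality in general.
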